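\documentclass[letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Oct}{\mathbb O}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\bG}{\mathbf G}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\sU}{\mathsf U}
\newcommand{\sM}{\mathsf M}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\OO}{{\rm O}}
\newcommand{\Ad}{{\rm Ad}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{\Large\bf Exceptional theta lifts with applications to the convexity bound for cusp forms in rank one}
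\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the convexity bound for sup-norms can fail for cusp forms on a negatively curved locally symmetric manifold of finite volume. On an arithmetic quotient of the octonionic hyperbolic plane we find Hecke--Maass cusp forms of eigenvalue $\Lambda$ with sup-norm $\gg\Lambda^{13/3}$, whereas the convexity bound is $\Lambda^{15/4}$. The proof uses the theta correspondence for $G_2\times F_4\subset E_8$. In the opposite direction, we prove that every Hecke--Maass cusp form of level one on $\OO(1,8n+1)$ satisfies the convexity bound on the whole quotient.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we study how large a cusp form can be on a non-compact locally symmetric space $X$ of rank one and finite volume. If $\phi$ is a cusp form with Laplace eigenvalue $\Lambda>0$, the theorem of Avakumovi\'c, Levitan and H\"ormander \cite{Ho} gives
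\begin{equation}\label{convex}
|\phi(z)|\ll\Lambda^{\frac{\dim X-1}{4}}\|\phi\|_2
\end{equation}
for $z$ in a fixed compact set. We call (\ref{convex}) the convexity bound. In their work on Borcherds lifts to $\OO(1,8n+1)$, Marshall, Narita and Pitale \cite{MNP} discuss two general questions. Does (\ref{convex}) hold uniformly on $X$? Do cusp forms attain their suprema in a fixed compact set?

The first question has a positive answer for Hecke--Maass forms on $\GL_2$ over $\Q$ \cite{IS,Sa} and over number fields \cite{BHMM}, and on $\GL_3$ \cite{BHM}. Brumley and Templier \cite{BT} showed that the answer is negative for $\PGL_n$ with $n\ge6$. Their examples have rank at least five and come from the size of Whittaker functions in high rank. We know of no earlier example in rank one.

Throughout, a Hecke--Maass form is an eigenfunction of the Laplacian and of the Hecke operators at all odd primes.

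\subsection*{Failure of the convexity bound in negative curvature}

Let $H$ be the group of type $F_4$ and real rank one defined over $\Z$ in Section \ref{groups}. Its symmetric space $H(\R)/K$ is the octonionic hyperbolic plane, which has dimension $16$. We write Laplace eigenvalues as $\Lambda=121+t^2$, so that the convexity bound is $t^{15/2}$. Our main result is the following.

\begin{theorem}\label{main}
Let $X=H(\Z)\backslash H(\R)/K$. There is a constant $C$ such that, for every large $T$, there is a Hecke--Maass cusp form $\phi$ on $X$ with $|t-T|\le C$ and
$$\frac{\|\phi\|_\infty}{\|\phi\|_2}\gg t^{26/3}\asymp\Lambda^{13/3}.$$
The same form satisfies $\|\phi\|_q\gg t^{\frac{26}3-\frac{68}{3q}}\|\phi\|_2$ for all $2\le q<\infty$.
\end{theorem}

\begin{corollary}\label{cor}
There is a locally symmetric manifold of finite volume, with sectional curvatures in $[-4,-1]$, carrying a sequence of cusp forms with $\Lambda\to\infty$ and the following properties.
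\begin{enumerate}
\item They exceed the convexity bound by a factor $\gg\Lambda^{7/12}$.
\item For every $q>40/7$, they violate the $L^q$ bound that Sogge \cite{So} proved on compact manifolds.
\item They attain their suprema only at points of height $\gg\Lambda^{7/132}$ in the cusps.
\end{enumerate}
\end{corollary}

\subsection*{The convexity bound on $\OO(1,8n+1)$}

Let $L$ be an even unimodular lattice of rank $N=8n$, and let $\Gamma_L\subset\OO(1,N+1)$ be the stabilizer of $L\oplus\Z^2$, where $\Z^2$ is the hyperbolic plane. Here the convexity bound is $\Lambda^{N/4}$. For the Borcherds lifts of Maass forms, \cite{MNP} obtains the larger exponent $\frac N4+\frac{N(1+2\vartheta)}{8(N+1+2\vartheta)}+\epsilon$, with $\vartheta=7/64$. We remove the excess, and we do not assume that the form is a lift.

\begin{theorem}\label{real}
Every Hecke--Maass cusp form $F$ for $\Gamma_L$ satisfies
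$$\|F\|_\infty\ll_N\Lambda^{N/4}\|F\|_2 .$$
Moreover, at a point $z$ of height $y\ge1$ in any cusp,
$$|F(z)|\ll_N\Lambda^{N/4}\big(y^{-1/4}+\Lambda^{-1/24}\big)\log(2+\Lambda)\,\|F\|_2 .$$
\end{theorem}

\subsection*{Vanishing of the first Fourier coefficient}

We now outline the proof of Theorem \ref{main}. Let $A(\phi)$ be the first Fourier coefficient of $\phi$, normalized as in Section \ref{forms}. The transition range of the Bessel function gives $\|\phi\|_\infty\gg|A(\phi)|t^{11+1/6}$, as in \cite{Sa,MNP}. We show that $\sum|A(\phi)|^2\gg1$ when $\phi$ runs over an orthonormal basis of the cusp forms with $|t-T|\le C$.

Weyl's law suggests that this sum has about $T^{15}$ terms. If they were of equal size, the resulting lower bound would be far below (\ref{convex}). However, we prove in Theorem \ref{sparse} that only $O(T^5)$ systems of Hecke eigenvalues contribute. The reason is that $A(\phi)$ is a non-zero multiple of a Whittaker coefficient of the theta lift of $\phi$ to the split group $G_2$, where there are few forms available. The exponent in Theorem \ref{main} is $11+\frac16-\frac52$.

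The idea of combining a mean value with a count of distinguished forms is due to Rudnick and Sarnak \cite{RS}, and was developed for orthogonal groups by Brumley and Marshall \cite{BM}. They apply it to values at fixed points, where (\ref{convex}) cannot fail. For earlier period relations in exceptional theta correspondences see Ginzburg--Jiang \cite{GJ} and Gan--Gomez \cite{GG}. Our treatment of constant terms follows the pattern of the tower property in \cite{GRS}.

\begin{remark}
We do not prove that $13/3$ is the largest exponent occurring on $X$. Nor do we settle the first question for complex and quaternionic hyperbolic spaces. For the mechanism above to beat (\ref{convex}), a Fourier coefficient must be carried by fewer than $T^{m+1/3}$ forms, where $m=0,1,3,7$ in the real, complex, quaternionic and octonionic cases.
\end{remark}

\subsection*{Outline of the paper}

Section \ref{prelim} introduces the group $H$ and its Maass forms. Section \ref{mean} proves the lower bound for the mean square of $A(\phi)$. In Section \ref{theta} we compute the Fourier coefficients of the theta lift, and in Section \ref{count} we count the forms on $G_2$ that can occur. Section \ref{sup} contains the proofs of the results stated above.

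\section{Classical automorphic forms}\label{prelim}

\subsection{Algebraic groups}\label{groups}

We write $e(x)=\exp(2\pi ix)$. Let $\Oct$ be the definite octonion algebra over $\Q$, with norm $|x|^2=x\bar x$. Let $\cO$ be Coxeter's maximal order, which is self-dual for $(x,x')={\rm tr}(x\bar x')$.

Let $J$ be the space of Hermitian $3\times3$ matrices over $\Oct$, and $J_\Z$ the lattice of those with entries in $\cO$. The space $J$ carries the cubic norm $\det$, the adjoint $b\mapsto b^\#$, its polarization $b\times b'$, and the positive definite trace form $(\,,)$. We write $J^\vee$ for a second copy of $J$, viewed as its dual, so that $\#$ interchanges $J$ and $J^\vee$. Let $e_1,e_2,e_3$ be the diagonal idempotents and $I$ their sum. Put
$$E=\begin{bmatrix}0&0&1\\0&-1&0\\1&0&0\end{bmatrix},\qquad
b(\lambda,\tau)=\begin{bmatrix}\tau&\lambda&0\\\bar\lambda&0&0\\0&0&0\end{bmatrix}.$$
One checks that
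\begin{equation}\label{ident}
\det E=1,\qquad E^\#=E,\qquad b(\lambda,\tau)^\#=-|\lambda|^2e_3,\qquad e_3\times E^\#=-e_1 .
\end{equation}

Let $H$ be the group of linear automorphisms of $J_\Z$ that preserve $\det$ and fix $E$. It acts on $J^\vee$ by the contragredient. It is a semisimple group scheme over $\Z$ of type $F_4$, and $H(\R)=F_{4(-20)}$; see \cite{Gr,Al}. The stabilizer $K\simeq{\rm Spin}(9)$ of $I$ is a maximal compact subgroup of $H(\R)$. We set $\Gamma=H(\Z)$. By strong approximation, $\Gamma\backslash H(\R)=H(\Q)\backslash H(\A)/H(\widehat\Z)$.

Let $a_y\in H$ act by $b\mapsto dbd$ with $d={\rm diag}(y,1,y^{-1})$. This cocharacter defines the parabolic subgroup $P=MU$, which is the stabilizer of $\Q e_1\subset J$ and also of $\Q e_3\subset J^\vee$. It acts on the Lie algebra of $U$ with weights $y$ and $y^2$, of multiplicities $8$ and $7$. We have
\begin{equation}\label{action}
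a_y\,b(\lambda,\tau)=b(y\lambda,y^2\tau),\qquad u\,b(\lambda,\tau)=b\big(\lambda,\tau+(x(u),\lambda)\big)\quad(u\in U),
\end{equation}
where $x:U/[U,U]\to\Oct$ is an isomorphism.

The image of $U(\Z)$ is $\cO$. Indeed, let $\varepsilon_{ij}(x)$ be the map $b\mapsto gbg^*$, where $g$ is the elementary matrix with entry $x$ in position $(i,j)$. Given $x\in\cO$, choose $w\in\cO$ of trace $-|x|^2$. Then $\varepsilon_{13}(w)\varepsilon_{12}(x)\varepsilon_{23}(\bar x)$ fixes $E$ and has image $x$.

Finally, $M(\R)=\{a_y:y>0\}\times M_K$ with $M_K\simeq{\rm Spin}(7)\subset K$. The group $M_K$ fixes $\tau$ and acts on $\lambda$ by the spin representation, so it is transitive on the sphere $|\lambda|=1$. The group $\Gamma_\infty=\Gamma\cap P$ equals $U(\Z)M(\Z)$, and $M(\Z)\subset M_K$ is finite.

Call a non-zero $b\in J$ \emph{null} if $b^\#=0$ and $(b,E^\#)=0$. Call a non-zero $c\in J^\vee$ null if $c^\#=0$ and $(c,E)=0$. Call $b\in J$ \emph{nilpotent} if $(b,E^\#)=(b^\#,E)=\det b=0$. Every $b(\lambda,\tau)$ is nilpotent.

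\begin{lemma}\label{orbits}
\begin{enumerate}
\item The group $\Gamma$ has one cusp, that is, $H(\Q)=\Gamma P(\Q)$.
\item Let $b\in J$ and $c\in J^\vee$ be null or zero, not both zero, with $(b,c)=0$. There is a unique $\gamma\in\Gamma_\infty\backslash\Gamma$ with $\gamma b\in\Q e_1$ and $\gamma c\in\Q e_3$.
\item Let $b\in J$ be nilpotent and non-zero. There is a unique $\gamma\in\Gamma_\infty\backslash\Gamma$ such that $\gamma b$ has the form $b(\lambda,\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By strong approximation and the Iwasawa decomposition, the cusps correspond to $M(\Q)\backslash M(\A_f)/M(\widehat\Z)$. The centre of $M$ is $\mathbb G_m$, so this is also the class set of the adjoint group of $M$. That group is of type $B_3$, semisimple over $\Z$ and compact over $\R$. It is therefore the special orthogonal group of the $E_7$ lattice, and has class number one \cite{Gr}. This proves 1.

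The null lines in $J$, and those in $J^\vee$, form the homogeneous variety $H/P$. The group $H(\Q)$ is transitive on its rational points, and by 1 so is $\Gamma$. For 2, it remains to treat $b=e_1$ and $c\neq0$. Then $c_{11}=0$. Since the norm of $\Oct$ is definite, $c^\#=0$ forces the first row of $c$ to vanish. Next $(c,E)=0$ gives $c_{22}=0$, and then $c^\#=0$ gives $c_{23}=0$. Hence $c\in\Q e_3$.

In 3, if $b^\#=0$ then $b$ is null and 2 applies. Otherwise $b^\#$ is null, since $b^{\#\#}=\det(b)b=0$. So there is a unique $\gamma$ moving $b^\#$ into $\Q e_3$, and we replace $b$ by $\gamma b$. The Jordan product of $b$ and $b^\#$ is $\det(b)I=0$, so the third row of $b$ vanishes. Finally $(b,E^\#)=0$ gives $b_{22}=0$.
\end{proof}

\subsection{Maass forms and their Fourier coefficients}\label{forms}

In the coordinates $h=ua_yk$, the Haar measure of $H(\R)$ is $y^{-22}\,du\,\frac{dy}y\,dk$. We call $y$ the height, and scale the metric so that $\log y$ is arc length along $a_y$. The sectional curvatures then lie in $[-4,-1]$. For large $y_0$, the quotient $\Gamma_\infty\backslash\{y>y_0\}$ embeds in $X=\Gamma\backslash H(\R)/K$.

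Let $\Delta\ge0$ be the Laplacian. On a function $e((\mu,x(u)))\,y^{11}g(y)$ it acts through
\begin{equation}\label{radial}
g\mapsto\big(121-(y\partial_y)^2+\kappa^2|\mu|^2y^2\big)g,
\end{equation}
where $\kappa>0$ is a constant. For $t>0$ we put
$$k_t(v)=t^{1/2}e^{\pi t/2}K_{it}(v).$$
The following estimates are consequences of the uniform asymptotics of the Bessel function; see \cite{Bal} and \cite[Lemma 5.2]{MNP}.

\begin{lemma}\label{bessel}
There is $c>0$ such that the following hold for large $t$.
\begin{enumerate}
\item $k_t(v)\ll\min(t^{1/6},|1-v/t|^{-1/4})$ for $1\le v\le2t$, and $k_t(v)\ll e^{-cv}$ for $v\ge2t$.
\item $|k_t(v)|\gg t^{1/6}$ for $|v-t|\le ct^{1/3}$, and $\int_{t/4}^{t/2}k_t(v)^2\,dv/v\gg1$.
\end{enumerate}
\end{lemma}

Let $\phi$ be a cusp form on $X$ with eigenvalue $121+t^2$, where $t>0$. By (\ref{radial}), for $0\ne\mu\in\cO$ there is a number $A_\phi(\mu)$ with
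$$\int_{U(\Z)\backslash U(\R)}\phi(ua_y)\,e(-(\mu,x(u)))\,du=A_\phi(\mu)\,y^{11}k_t(\kappa|\mu|y).$$
We define the first Fourier coefficient of $\phi$, and a function on $U(\R)$, by
$$A(\phi)=\sum_{\mu\in\cO,\ |\mu|=1}A_\phi(\mu),\qquad \psi(u)=\sum_{\mu\in\cO,\ |\mu|=1}e((\mu,x(u))).$$
The function $ua_yK\mapsto\psi(u)$ is real and $\Gamma_\infty$-invariant, and
\begin{equation}\label{first}
\int_{U(\Z)\backslash U(\R)}\phi(ua_y)\psi(u)\,du=A(\phi)\,y^{11}k_t(\kappa y).
\end{equation}

\section{Mean square of the first Fourier coefficient}\label{mean}

We test against a wave packet placed high in the cusp. To separate the cusp forms from the Eisenstein series we use the device of Lindenstrauss and Venkatesh \cite{LV}, which compares a Hecke operator with a wave operator.

\begin{proposition}\label{mass}
There is $C>0$ such that, for large $T$,
$$\sum_{|t_\phi-T|\le C}|A(\phi)|^2\gg1,$$
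where $\phi$ runs over any orthonormal basis of cuspidal Laplace eigenfunctions.
\end{proposition}

\begin{proof}
{\bf The wave packet.} Fix a non-zero $\eta\in C_c^\infty((\frac14,\frac12))$. Put $g(y)=\eta(\kappa y/T)e^{iS(y)}$, where $S$ is real and $yS'(y)=(T^2-\kappa^2y^2)^{1/2}$. Let $\Psi$ be the function on $X$, supported in the cusp, given by
$$\Psi(ua_y)=\psi(u)y^{11}g(y).$$
Then $\|\Psi\|_2\asymp1$, and (\ref{radial}) gives $\|(\Delta-121-T^2)\Psi\|_2\ll T$. Hence the part of $\Psi$ with spectrum outside $|t-T|\le C$ has norm $O(1/C)$.

{\bf An operator that kills the continuous spectrum.} For a prime $p$, the set $\Gamma\backslash\Gamma a_p\Gamma$ has $p^{22}(1+O(1/p))$ elements. Fix $p$ so that this number is less than $2p^{22}$, and let
$$\cT f(h)=\sum_{\beta\in\Gamma\backslash\Gamma a_p\Gamma}f(\beta h).$$
By Lemma \ref{orbits} we may take every $\beta$ in $P(\Q)$. Then $\beta$ multiplies $y$ by some $\rho_\beta>0$, and acts on the coordinate $x(u)$ by a Euclidean similarity of ratio $\rho_\beta$.

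As there is one cusp, the continuous spectrum is spanned by the Eisenstein series attached to $y^{11+it}$. These are eigenfunctions of $\cT$ with eigenvalue $m(t)=\sum_\beta\rho_\beta^{11+it}$. By their functional equation, $m$ is even. So there are $p^{22}$ times as many cosets with $\rho_\beta=1/p$ as with $\rho_\beta=p$. By the choice of $p$, the only coset with $\rho_\beta=p$ is $\Gamma a_p$. Evenness also shows that the bounded operator
$$\mathcal B=\cT-\sum_\beta\rho_\beta^{11}\cos\big(\log\rho_\beta\cdot\sqrt{\Delta-121}\big)$$
vanishes on the continuous spectrum.

{\bf A lower bound for $\mathcal B\Psi$.} Let $\Psi'$ be the function supported in the cusp and given there by $\Psi'(h)=\Psi(a_ph)$. It has norm $\asymp1$, and its frequencies $\mu$ have length $p$. High in the cusp, $\Psi(\beta h)$ has frequencies of length $\rho_\beta$. Therefore $\langle\cT\Psi,\Psi'\rangle=\|\Psi'\|_2^2$.

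For bounded $s$, finite propagation speed shows that $\cos(s\sqrt{\Delta-121})\Psi$ is supported in the region $y\asymp T$. The wave equation there respects the Fourier decomposition, so this function only has frequencies of length $1$ and is orthogonal to $\Psi'$. We conclude that $\|\mathcal B\Psi\|_2\gg1$.

It follows that the projection of $\Psi$ to the discrete spectrum has norm $\gg1$. The residual eigenvalues are at most $121$. Taking $C$ large, we get $\sum_{|t_\phi-T|\le C}|\langle\phi,\Psi\rangle|^2\gg1$, with the sum over cusp forms. By (\ref{first}) and Lemma \ref{bessel}, each term is $\ll|A(\phi)|^2$.
\end{proof}

\section{The theta lift to $G_2$}\label{theta}

\subsection{The minimal modular form}

Let $\bG$ be the quaternionic group of type $E_8$ attached to $J$, as in \cite{Po1}. It has a Heisenberg parabolic subgroup $\bM\bN$. The centre $\bZ$ of $\bN$ is one-dimensional, and
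$$\bN/\bZ\simeq W=\Q\oplus J\oplus J^\vee\oplus\Q .$$
The group $\bM$ preserves a symplectic form $\langle\,,\rangle$ on $W$ up to a similitude $\nu$. Let $W_\Z$ be the lattice of integral quadruples.

A vector $\omega=(a,b,c,d)$ of rank one satisfies $b^\#=ac$, $c^\#=db$ and $(b,c)=3ad$; see \cite{GS}. Those with $a\ne0$ are exactly the vectors
$$\omega_a(b)=(a,\ b,\ b^\#/a,\ \det(b)/a^2).$$
Put $r_0=\omega_1(-iI)$. Then $|\langle\omega_1(b),r_0\rangle|=|\det(b+iI)|$. Diagonalizing $b$ and using continuity, we find
\begin{equation}\label{norm}
|\langle\omega,r_0\rangle|=\|\omega\|:=\big(a^2+(b,b)+(c,c)+d^2\big)^{1/2}
\end{equation}
for all real $\omega$ of rank one.

\begin{theorem}[Gan \cite{Ga}, Pollack \cite{Po1}]\label{GP}
There is an automorphic form $\theta$ on $\bG(\A)$ with values in ${\rm Sym}^8\C^2$, spherical at all finite places, whose components lie in the minimal representation. Its constant term along $\bZ$ is given on $\bG(\R)$ by
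$$\theta_\bZ=\theta_\bN+\sum_{\omega\in W_\Z\ \text{\rm of rank one}}c(\omega)\cW_\omega ,$$
with the following notation and properties.
\begin{enumerate}
\item $c(\omega)$ is the sum of the fourth powers of the positive integers dividing $\omega$.
\item For $n\in\bN(\R)$, $m\in\bM(\R)$ and $k$ in the maximal compact subgroup, we have $\cW_\omega(nmk)=e(\langle\omega,n\rangle)\,k^{-1}\cW_\omega(m)$. The components of $\cW_\omega(m)$ are
$$\cW^j_\omega(m)=|\nu(m)|^5\,(|z|/z)^jK_j(2\pi|z|),\qquad z=\langle\omega,mr_0\rangle,\quad|j|\le4 .$$
\item The components of $\theta_\bN(m)$ are multiples of $|\nu(m)|^5$, $|\nu(m)|^5\Phi(m)$ and $|\nu(m)|^5\Phi(mw_0)$, for a fixed $w_0\in\bM(\R)$. Here $\Phi$ is Kim's form of weight four on the exceptional tube domain \cite{Ki}, whose Fourier expansion is supported on the integral $S\in J^\vee$ with $S^\#=0$.
\end{enumerate}
\end{theorem}

Part 2 implies that
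\begin{equation}\label{equiv}
\cW_\omega(mg)=\cW_{m^{-1}\omega}(g)\qquad(g\in\bG(\R),\ m\in\bM(\R),\ \nu(m)=1).
\end{equation}
Together with (\ref{norm}), it also shows that $\sum_\omega c(\omega)\|\cW_\omega(g)\|$ has moderate growth in $g$.

\subsection{The dual pair}

The group $H$ embeds in $\bM$ by acting on $b$ and $c$. The inclusion $\Q E\subset J$ defines a split group $G\subset\bG$ of type $G_2$, which commutes with $H$; see \cite{Po1,Po2}. Since $E$ and $E^\#$ are integral, $\theta$ is right invariant under $G(\widehat\Z)\times H(\widehat\Z)$.

The Heisenberg parabolic subgroup of $G$ is $G\cap\bM\bN=M_1N_1$. Here $\bZ\subset N_1$, and $M_1\simeq\GL_2$ has the same centre as $\bM$. The characters of $N_1(\Z)\backslash N_1(\R)$ are indexed by $\Z^4$, and $e(\langle\omega,\cdot\rangle)$ restricts to the character with index
$${\rm pr}(a,b,c,d)=\big(a,(b,E^\#),(c,E),d\big).$$
One root subgroup of $M_1$ acts on $W$ by
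$$v_s(a,b,c,d)=\big(a+s(b,E^\#)+s^2(c,E)+s^3d,\ \ b+s\,c\times E^\#+s^2dE,\ \ c+sdE^\#,\ \ d\big).$$
The opposite root subgroup acts on the tube domain by the translations $sE$. The elements $v_s$ and the group $N_1$ generate a maximal unipotent subgroup of $G$. Let $N_2$ be the unipotent radical of the other standard maximal parabolic subgroup. It is generated by the $v_s$ and $N_1\cap N_2$. The characters of $N_1$ trivial on $N_1\cap N_2$ are those with index $(a,0,0,0)$.

Let $\cZ_H$ be the tensor product of the centre of the enveloping algebra of $H$ with its spherical Hecke algebras at the odd primes. Define $\cZ_G$ and $\cZ_{M_1}$ in the same way.

We use the usual coordinates for the root system $F_4$, in which $(1,0,0,0)$ is a short root. A Maass form on $X$ with parameter $t$ has infinitesimal character
$$\Lambda_t=(\tfrac{it}2,\tfrac52,\tfrac32,\tfrac12).$$
We identify the dual Cartan subalgebra of $G$ with the plane $\{(x,y,y,y)\}$, so that the short roots of $G$ are the six roots of $F_4$ in this plane.

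\begin{theorem}[\cite{HPS}, \cite{Li}, \cite{SW}]\label{match}
There is a homomorphism $\xi:\cZ_H\to\cZ_G$, defined place by place, such that $z$ and $\xi(z)$ act identically on the smooth $G(\widehat\Z)\times H(\widehat\Z)$-fixed vectors of the minimal representation. At the real place, $\xi$ pulls the infinitesimal character $\zeta$ of $G$ back to the infinitesimal character $\zeta+(0,1,0,-1)$ of $H$.
\end{theorem}

The statement at finite places is due to Savin and Woodbury. The one at the real place is due to Huang, Pand\v zi\'c and Savin, and to Li. It says that $z-\xi(z)$ lies in the Joseph ideal, so it does not depend on the real form of the pair.

\subsection{Fourier coefficients of the lift}

Let $\phi$ be a cusp form on $X$ with parameter $t>0$. For $g\in G(\A)\bG(\R)$ we define
$$\Theta(g)=\int_{H(\Q)\backslash H(\A)}\theta(hg)\phi(h)\,dh .$$
The integral converges because $\phi$ decreases rapidly. For $g\in\bG(\R)$ it may be taken over $\Gamma\backslash H(\R)$. For each fixed $g\in\bG(\R)$, the function $g'\mapsto\Theta(g'g)$ on $G(\Q)\backslash G(\A)/G(\widehat\Z)$ is smooth and of uniform moderate growth. Letting $g$ vary amounts to varying the archimedean vector in the minimal representation.

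Let $\Theta_a$ be the Fourier coefficient of $\Theta$ along $N_1$ with index $(a,0,0,0)$. Thus $\Theta_0$ is the constant term. For $a,l\in\Z$ and $g\in\bG(\R)$, put
$$I_{a,l}(g)=\int_0^1\Theta_a(v_sg)\,e(-ls)\,ds .$$

\begin{proposition}\label{coeff}
\begin{enumerate}
\item Under left translation by the connected centre of $M_1(\R)$, the function $\Theta_0$ transforms by a character that is independent of $\phi$.
\item $I_{a,0}=0$ for every $a\in\Z$.
\item If $A(\phi)\ne0$, then $I_{1,1}$ is not identically zero.
\end{enumerate}
\end{proposition}

\begin{proof}
We obtain $\Theta_a$ by integrating against $\phi$ the terms in Theorem \ref{GP} with ${\rm pr}(\omega)=(a,0,0,0)$, together with $\theta_\bN$ if $a=0$. All sums and integrals converge absolutely. We shall use Lemma \ref{orbits} to unfold them into the form
\begin{equation}\label{unfold}
\int_{\Gamma_\infty\backslash H(\R)}\phi(h)f(h)\,dh .
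\end{equation}
Since $\phi$ is cuspidal, (\ref{unfold}) vanishes whenever $f$ is left $U(\R)$-invariant. Terms that are constant in $h$ also contribute nothing.

{\bf The case $a=0$.} Let $\omega$ have rank one and ${\rm pr}(\omega)=0$. Then $\omega=(0,b,c,0)$ with $(b,c)$ as in part 2 of Lemma \ref{orbits}. So these terms unfold to a sum over vectors in $(0,\Q e_1,\Q e_3,0)$. Such vectors are fixed by $U$, and by (\ref{equiv}) their contribution is zero. Therefore
$$\Theta_0(g)=\int_{\Gamma\backslash H(\R)}\theta_\bN(hg)\phi(h)\,dh .$$
By the Iwasawa decomposition it is enough to consider $g\in\bM(\R)$. The component $|\nu|^5$ is constant in $h$. The two components involving $\Phi$ have the same central character, which proves 1.

Next, average $\Theta_0$ over the translations by $sE$, $s\in\R/\Z$. This keeps the terms of Kim's form with $(S,E)=0$, so that $S$ is zero or null. The term indexed by $S$ is left invariant under the stabilizer of $S$ in $H(\R)$. The term $S=0$ is thus constant in $h$. The others unfold to $S\in\Q e_3$, and these vectors are fixed by $U$. So the average is zero. Conjugating by the Weyl element of $M_1(\Z)$ gives $I_{0,0}=0$.

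{\bf The case $a\neq0$.} Now $\omega=\omega_a(b)$ with $b$ nilpotent. The term $b=0$ is constant in $h$. Write $\omega_a(\lambda,\tau)=\omega_a(b(\lambda,\tau))$. By part 3 of Lemma \ref{orbits}, $I_{a,l}(g)$ equals (\ref{unfold}) with
$$f(h)=\int_0^1\sum_{\lambda,\tau}c(\omega_a(\lambda,\tau))\,\cW_{\omega_a(\lambda,\tau)}(v_shg)\,e(-ls)\,ds .$$
The sum is over non-zero $(\lambda,\tau)\in\cO\times\Z$ for which $m_\lambda=|\lambda|^2/a$ is an integer. By (\ref{ident}), (\ref{action}) and (\ref{equiv}), for $u\in U(\R)$ we have
\begin{equation}\label{shift}
\cW_{\omega_a(\lambda,\tau)}(v_suhg)=\cW_{\omega_a(\lambda,\ \tau-sm_\lambda-(x(u),\lambda))}(hg).
\end{equation}
The terms with $\lambda=0$ are $U(\R)$-invariant, and we discard them.

Suppose $l=0$, and fix $\lambda\ne0$. The coefficient $c(\omega_a(\lambda,\tau))$ depends only on $\tau$ modulo $m_\lambda$. Summing (\ref{shift}) over one residue class of $\tau$ and integrating over $s$ gives
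$$\frac1{|m_\lambda|}\int_\R\cW_{\omega_a(\lambda,\tau)}(hg)\,d\tau .$$
This does not depend on $u$. Hence $I_{a,0}=0$, which completes the proof of 2.

{\bf The Whittaker coefficient.} Let $a=l=1$. Then $c(\omega_1(\lambda,\tau))=1$. By Poisson summation, the sum of (\ref{shift}) over $\tau\in\Z$ is
$$\sum_{j\in\Z}e\big(js|\lambda|^2+j(x(u),\lambda)\big)\int_\R\cW_{\omega_1(\lambda,\tau)}(hg)\,e(j\tau)\,d\tau .$$
Integration against $e(-s)$ forces $j|\lambda|^2=1$, so $j=|\lambda|=1$. We now integrate over $U(\Z)\backslash U(\R)$. Up to a positive constant, $I_{1,1}(g)$ is
$$\sum_{|\lambda|=1}A_\phi(-\lambda)\int_0^\infty\!\!\int_\R\int_K\cW_{\omega_1(\lambda,\tau)}(a_ykg)\,e(\tau)\,y^{-11}k_t(\kappa y)\,dk\,d\tau\,\frac{dy}y .$$
Since $M_K$ is transitive on the unit sphere, the triple integral is independent of $\lambda$. Call it $\mathcal I_t(g)$. The sum is then $A(\phi)\mathcal I_t(g)$.

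It remains to show that $\mathcal I_t\ne0$. Take $g=n\in\bN(\R)$, and put
$$b'=k^{-1}b(\lambda/y,\tau/y^2),\qquad\omega'=\omega_1(b').$$
By Theorem \ref{GP} and (\ref{norm}),
$$\cW^0_{\omega_1(\lambda,\tau)}(a_ykn)=e(\langle\omega',n\rangle)K_0(2\pi\|\omega'\|).$$
So the middle component of $\mathcal I_t(n)$ is the Fourier transform of the image, under $(y,\tau,k)\mapsto\omega'$, of the measure
$$K_0(2\pi\|\omega'\|)\,e(\tau)\,y^{-11}k_t(\kappa y)\,dk\,d\tau\,\frac{dy}y .$$
This measure is finite, because $\|\omega'\|\ge\max(1,y^{-2},|\tau|y^{-2})$ and $k_t$ is bounded and decays exponentially.

The element $b'$ has trace $\tau/y^2$, and $b'^\#$ has trace $-1/y^2$. Hence $\omega'$ determines $y$ and $\tau$, and the density is constant on the fibres of the map. As $K_0>0$, the image measure is non-zero. So is its Fourier transform.
\end{proof}

For a Hecke--Maass form $\phi$, let $\chi_\phi$ be the character by which $\cZ_H$ acts on it. Let ${\rm res}:\cZ_G\to\cZ_{M_1}$ be the Harish-Chandra--Satake homomorphism, which describes the action of $\cZ_G$ on left $N_1(\A)$-invariant functions after restriction to $M_1(\A)$.

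\begin{corollary}\label{dichotomy}
Let $\phi$ be a Hecke--Maass cusp form with $t>0$ and $A(\phi)\ne0$. Then one of the following holds.
\begin{enumerate}
\item $\chi_\phi=\chi_\sigma\circ\xi$ for a cuspidal representation $\sigma$ of $G(\A)$ of level one.
\item $\chi_\phi=\chi_\sigma\circ{\rm res}\circ\xi$ for a cuspidal representation $\sigma$ of $\GL_2(\A)$ of level one, whose central character is independent of $\phi$.
\end{enumerate}
Here $\chi_\sigma$ is the character by which $\cZ_G$, respectively $\cZ_{M_1}$, acts on the level one vectors of $\sigma$.
\end{corollary}

\begin{proof}
The Weyl group of $F_4$ contains $-1$, so each $z\in\cZ_H$ is its own transpose. By Theorem \ref{match}, $\xi(z)$ acts on every function $g'\mapsto\Theta(g'g)$ by the scalar $\chi_\phi(z)$.

Suppose that $\Theta_0$ vanishes on $\bG(\R)$. The constant term along $N_2$ is $\sum_aI_{a,0}=0$. At level one it is enough to check cuspidality at real points, so each function $\Theta(\cdot\,g)$ is cuspidal. It is therefore rapidly decreasing, together with its derivatives \cite[I.2]{MW}. By Proposition \ref{coeff}, some component of it is non-zero for some $g$. Projecting this component to an irreducible cuspidal representation gives 1.

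Otherwise choose $g$ with $\Theta_0(g)\neq0$. The function $m\mapsto\Theta_0(mg)$ on $M_1(\Q)\backslash M_1(\A)$ has level one and a fixed central character. It is cuspidal because $I_{0,0}=0$. The same projection gives 2.
\end{proof}

\section{Counting the lifts}\label{count}

The representations in Corollary \ref{dichotomy} have infinitesimal characters close to a wall of the Weyl chamber. We count them with Bessel's inequality. The test vectors are microlocalized in the sense of Nelson and Venkatesh \cite{NV}, and the truncation of the cusp is similar to that in \cite{BM}.

\begin{proposition}\label{G2count}
Fix a short root $\varpi$ of $G$, a finite subset $\mathcal F$ of the real span of the roots, and $C>0$. Consider mutually orthogonal irreducible subrepresentations $\sigma$ of $L^2_{\rm cusp}(G(\Z)\backslash G(\R))$, each with infinitesimal character in $\mathcal F+\frac{it}2\varpi$ for some $t$ with $|t-T|\le C$. Their number is $O(T^5)$.
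\end{proposition}

\begin{proof}
{\bf Test vectors.} Let $Q=M_QN_Q$ be a maximal parabolic subgroup of $G(\R)$ whose Levi factor $M_Q\simeq\GL_2(\R)$ is the centralizer of $\varpi$. The group $N_Q$ and its opposite $\bar N_Q$ have dimension $5$. We apply the reduction of the unitary dual to real infinitesimal character \cite[Theorem 16.10]{Kn}. It shows that $\sigma$ is unitarily induced from a representation $\delta\otimes e^{it\ell}$ of $M_Q$. Here $\ell:M_Q\to\R$ is a fixed homomorphism, and $\delta$ is an irreducible unitary representation whose infinitesimal character lies in a fixed finite set. There are finitely many such $\delta$, and we fix a smooth unit vector $w$ in each.

Realize $\sigma$ on $L^2(\bar N_Q,\delta)$, and consider the unit vector
$$v(\exp Y)=T^{5/4}\eta(T^{1/2}Y)\,w,$$
where $\eta$ is a fixed smooth function of compact support and $L^2$-norm one. The Lie algebra acts in this model by first order operators, and $\|\sigma(Y')v\|\ll T$ for each fixed $Y'$.

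For small $c>0$, let $\Omega$ be the set of products $\bar nmn\in\bar N_QM_QN_Q$ with $m$ within $c$ of the identity, and $\bar n$, $n$ within $cT^{-1/2}$ of the identity. Then ${\rm vol}(\Omega)\asymp_cT^{-5}$. For such elements we claim that
$$\langle\sigma(\bar n)v,v\rangle=1+O(c),\quad\langle\sigma(m)v,v\rangle=e^{iT\ell(m)}+O(c),\quad\langle\sigma(n)v,v\rangle=1+O(c).$$
The first holds because $\bar n$ acts by translation. The second holds because $m$ acts by conjugation on $\bar N_Q$ and by $\delta(m)e^{it\ell(m)}$ on the values, and $t-T$ is bounded.

For the third, write $\exp(Y)\,n=n'm'\exp(Y'')$ with $n'\in N_Q$ and $m'\in M_Q$. The pair $(m',Y'')$ is a smooth function of $(Y,n)$, and equals $(1,Y)$ when $Y=0$ or $n=1$. On the support of $v$ it therefore differs from $(1,Y)$ by $O(c/T)$. In particular $e^{it\ell(m')}=1+O(c)$, and the claim follows.

Let $f$ be the function supported on $\Omega$ with $f(\bar nmn)=e^{-iT\ell(m)}/{\rm vol}(\Omega)$. Fixing $c$ small enough, we obtain
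\begin{equation}\label{reproduce}
\|\sigma(f)v-v\|\le\tfrac14\quad\text{for every }\sigma,\qquad\|f\|_2^2\ll T^5 .
\end{equation}
Let $\varphi_\sigma$ be the function on $G(\Z)\backslash G(\R)$ corresponding to $v$. These functions are orthonormal.

{\bf Truncation.} Take a Siegel set covering the quotient. Its elements are $g=nak$ with $n$ bounded and $\alpha_1(a),\alpha_2(a)\gg1$, where $\alpha_j$ is the simple root occurring in $N_j$. The measure is $\delta_B(a)^{-1}dn\,da\,dk$, with $\delta_B$ the modular character. Put ${\rm ht}(g)=\max_j\alpha_j(a)$. On the Lie algebra $\mathfrak n_j$ of $N_j$, the map $\Ad(g^{-1})$ has norm $O(1/\alpha_j(a))$.

By cuspidality, $\varphi_\sigma(g)$ is an average of the differences
$$\varphi_\sigma(g)-\varphi_\sigma(\exp(Y)g)=-\int_0^1\big((\Ad(g^{-1})Y)\varphi_\sigma\big)(\exp(sY)g)\,ds$$
over $Y$ in a bounded subset of $\mathfrak n_j$. The points $\exp(sY)g$ lie in a fixed larger Siegel set. Hence the $L^2$-norm of $\varphi_\sigma$ on the region $\alpha_j(a)\ge R$ is $O(T/R)$.

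Let $\mathfrak S$ be the part of the Siegel set with ${\rm ht}(g)\le C'T$. For $C'$ large, this estimate and (\ref{reproduce}) give
\begin{equation}\label{half}
\|\sigma(f)\varphi_\sigma\|_{L^2(\mathfrak S)}\ge\tfrac12 .
\end{equation}

{\bf Bessel's inequality.} Let $\mathcal R(g)=\{\gamma\in G(\Z):g^{-1}\gamma g\in\Omega\Omega^{-1}\}$. Applying Bessel's inequality to the function $x\mapsto\sum_\gamma f(g^{-1}\gamma x)$ gives
\begin{equation}\label{Bessel}
\sum_\sigma|(\sigma(f)\varphi_\sigma)(g)|^2\le\#\mathcal R(g)\,\|f\|_2^2 .
\end{equation}
By reduction theory, the number of $\gamma\in G(\Z)$ with $g^{-1}\gamma g$ in a fixed compact set is $O(\delta_B(a))$. We claim that
\begin{equation}\label{thin}
\#\mathcal R(g)\ll\epsilon\,\delta_B(a),\qquad\epsilon=T^{-1/2}+{\rm ht}(g)^{-1}.
\end{equation}

Let $Z_0$ span the centre of the Lie algebra $\mathfrak m_Q$ of $M_Q$. Every element of $\Omega\Omega^{-1}$ moves $Z_0$ by $O(T^{-1/2})$. Choose $j$ with $\alpha_j(a)={\rm ht}(g)$. Since $\dim\mathfrak n_j=5>4=\dim\mathfrak m_Q$, there is a unit vector $Y_0\in\Ad(g^{-1})\mathfrak n_j$ orthogonal to $\mathfrak m_Q$. Then $\|[Y_0,Z_0]\|\gg1$. So $s\mapsto\Ad(\exp sY_0)Z_0$ is uniformly bi-Lipschitz on a fixed interval $[0,s_0]$.

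Some lattice in $\mathfrak n_j$ exponentiates into $G(\Z)$. Hence, for each $s\in[0,s_0]$, there is $\gamma_s\in G(\Z)$ with $g^{-1}\gamma_sg$ within $O(\epsilon)$ of $\exp(sY_0)$. For $\gamma\in\gamma_s\mathcal R(g)$ we then have
$$\Ad(g^{-1}\gamma g)Z_0=\Ad(\exp sY_0)Z_0+O(\epsilon).$$
Let $s$ run over the multiples of $C''\epsilon$ in $[0,s_0]$, with $C''$ large. This produces $\gg1/\epsilon$ disjoint sets $\gamma_s\mathcal R(g)$, all of which are conjugated by $g^{-1}$ into a fixed compact set. This proves (\ref{thin}).

We integrate (\ref{Bessel}) over $\mathfrak S$ and use (\ref{half}). The number of $\sigma$ is
$$\ll T^5\iint_{1\ll\alpha_1,\alpha_2\le C'T}\big(T^{-1/2}+(\alpha_1\alpha_2)^{-1/2}\big)\frac{d\alpha_1}{\alpha_1}\frac{d\alpha_2}{\alpha_2}\ll T^5 .\qedhere$$
\end{proof}

\begin{theorem}\label{sparse}
Fix $C>0$. The Hecke--Maass cusp forms $\phi$ on $X$ with $|t-T|\le C$ and $A(\phi)\ne0$ give rise to $O(T^5)$ distinct characters $\chi_\phi$.
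\end{theorem}

\begin{proof}
Attach to each character a representation $\sigma$ as in Corollary \ref{dichotomy}. In both cases $\sigma$ determines $\chi_\phi$.

In the first case, let $\zeta$ be the infinitesimal character of $\sigma$. By Theorem \ref{match}, $\zeta+(0,1,0,-1)$ is conjugate to $\Lambda_t$ under the Weyl group of $F_4$. So ${\rm Re}\,\zeta$ lies in a fixed finite set. Also, ${\rm Im}\,\zeta$ is $t/2$ times a short root of $F_4$ lying in the plane $\{(x,y,y,y)\}$, that is, a short root of $G$. We may conjugate this root to $\varpi$. Inequivalent cuspidal representations are orthogonal, so Proposition \ref{G2count} leaves $O(T^5)$ choices for $\sigma$.

In the second case the same relation holds up to a fixed shift of $\zeta$. Thus $\sigma$ has infinitesimal character of size $O(T)$. It comes from a Maass form for ${\rm SL}_2(\Z)$ of spectral parameter $O(T)$, or from a holomorphic form of weight $O(T)$. There are $O(T^2)$ of these.
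\end{proof}

\section{Sup-norm bounds}\label{sup}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

Let $C$ be as in Proposition \ref{mass}. Decompose the space of cusp forms with $|t-T|\le C$ into joint eigenspaces for $\cZ_H$. On each of them $A$ is a linear functional, so there is an orthonormal basis with at most one member outside its kernel. By Proposition \ref{mass} and Theorem \ref{sparse}, some Hecke--Maass cusp form $\phi$ in this range has
$$\|\phi\|_2=1,\qquad|A(\phi)|\gg T^{-5/2}.$$
By (\ref{first}) and Lemma \ref{bessel}, for $|\kappa y-t|\le ct^{1/3}$ we have
$$\int_{U(\Z)\backslash U(\R)}|\phi(ua_y)|\,du\gg t^{-5/2}\,t^{11}\,t^{1/6}=t^{26/3}.$$
This gives the bound for $\|\phi\|_\infty$. The corresponding region of the cusp has volume $\asymp t^{-22-2/3}$, so H\"older's inequality gives the bound for $\|\phi\|_q$. This proves Theorem \ref{main}.

For the corollary, pull these forms back to the quotient by a torsion-free subgroup of finite index in $\Gamma$. Part 1 holds because $\frac{13}3-\frac{15}4=\frac7{12}$. In dimension $16$, Sogge's exponent of $t$ is $\frac{15}2-\frac{16}q$ for $q\ge\frac{34}{15}$. It is smaller than $\frac{26}3-\frac{68}{3q}$ when $q>\frac{40}7$, which is part 2.

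Finally, a unit ball in $H(\R)/K$ centred at height $y\gg1$ covers its image in $X$ at most $O(y^{22})$ times. The local form of (\ref{convex}) on this ball gives $|\phi(ua_y)|\ll t^{15/2}y^{11}$. So the supremum can be attained only where $y\gg t^{7/66}$, which is part 3.\qed

\subsection{Proof of Theorem \ref{real}}

We now work on $\OO(1,N+1)$, with the Iwasawa coordinates $n(x)a_y$ of \cite{MNP}. Let $\|F\|_2=1$ and $\Lambda=N^2/4+r^2$. We may assume that $r$ is large. Implied constants depend on $N$.

View $F$ as a function on even unimodular lattices in $\R^{1,N+1}$. For each even unimodular lattice $L'\subset L\otimes\Q$, its value at $(n(x)a_y)^{-1}(L'\oplus\Z^2)$ has an expansion
\begin{equation}\label{expansion}
F_{L'}(x,y)=\sum_{0\ne\lambda\in L'}B(L',\lambda)\,y^{N/2}k_r(4\pi|\lambda|y)\,e((\lambda,x)),
\end{equation}
where now $|\lambda|^2=\frac12(\lambda,\lambda)$. The cusps correspond to the finitely many isometry classes of $L'$. We set $B(L',\lambda)=0$ for $\lambda\notin L'$.

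Let $\mathcal V_m$ be the space of isometry-invariant functions on pairs $(L',\lambda)$ with $\lambda\in L'$ and $|\lambda|^2=m$. Give it the norm
$$\|b\|^2=\sum_{[L']}\frac1{\#\OO(L')}\sum_\lambda|b(L',\lambda)|^2 .$$
Let $B_m\in\mathcal V_m$ be the restriction of $B$. We integrate $|F|^2$ over fixed neighbourhoods of the cusps and apply Parseval's identity. By part 2 of Lemma \ref{bessel}, there is $c_1>0$ with
\begin{equation}\label{parseval}
\sum_{m\le c_1r^2}\|B_m\|^2\ll1 .
\end{equation}

The next lemma plays the role of the identity $\lambda(p)^2-\lambda(p^2)=1$ in the amplifier of \cite{IS}. It requires no bound on the Hecke eigenvalues.

\begin{lemma}\label{spread}
If $p$ is an odd prime not dividing $m$, then $\|B_m\|^2\ll\|B_{mp^2}\|^2+\|B_{mp^4}\|^2$.
\end{lemma}

\begin{proof}
Let $\sU b(L',\lambda)=b(L',\lambda/p)$. This is an isometry $\mathcal V_j\to\mathcal V_{jp^2}$, with adjoint $\sU^*b(L',\lambda)=b(L',p\lambda)$. For $\lambda\in L'$ put
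$$\sM b(L',\lambda)=p^{1-N/2}\sum_{L''}b(L'',\lambda),$$
where $L''$ runs over the Kneser $p$-neighbours of $L'$. The operator $\sM$ is self-adjoint on each $\mathcal V_j$.

The $p$-neighbour operator on lattices in $\R^{1,N+1}$ acts on the coefficients by $p^{N/2}(\sU+\sM+\sU^*)$; cf.\ \cite{Su}. To see this, index the neighbours of $L'\oplus\Z^2$ by the isotropic lines modulo $p$.
\begin{itemize}
\item The line defining the cusp contributes $F_{L'}(px,py)$.
\item The lines not orthogonal to it contribute $\sum_{u\in L'/pL'}F_{L'}(\frac{x+u}p,\frac yp)$.
\item The remaining lines contribute $\sum_{L''}\sum_{u\in L'/(L'\cap L'')}F_{L''}(x+u,y)$.
\end{itemize}
Inserting (\ref{expansion}), these give $p^{N/2}\sU$, $p^{N/2}\sU^*$ and $p^{N/2}\sM$ respectively.

Although $\sM$ has large norm, the commutator $\mathsf D=\sM\sU-\sU\sM$ is bounded. Indeed, $\mathsf Db(L',\lambda)$ vanishes if $\lambda\in pL'$. Otherwise it equals $p^{1-N/2}\sum_{L''}b(L'',\lambda/p)$, and at most one neighbour $L''$ contains $\lambda/p$. Each lattice has at most $4p^{N-2}$ neighbours. By the symmetry of the neighbour relation, $\|\mathsf D\|\le2$.

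Write $b_j=B_{mp^{2j}}$. Since $F$ is an eigenform and $p\nmid m$, there is a real number $\eta$ with
$$(\eta-\sM)b_0=\sU^*b_1,\qquad(\eta-\sM)b_1=\sU b_0+\sU^*b_2 .$$
Pair the second equation with $\sU b_0$ and use the first. The result is
$$\|\sU^*b_1\|^2-\langle b_1,\mathsf Db_0\rangle=\|b_0\|^2+\langle b_2,\sU^2b_0\rangle .$$
Hence $\|b_0\|^2\le\|b_1\|^2+(2\|b_1\|+\|b_2\|)\|b_0\|$, and the lemma follows.
\end{proof}

We deduce that, for $1\le Z\le c_1r^2$,
\begin{equation}\label{short}
\sum_{m\le Z}\|B_m\|^2\ll\min\big(1,\ (Z/r^2)^{1/4}\log^2r\big).
\end{equation}
Put $Y=(c_1r^2/Z)^{1/4}$. By (\ref{parseval}) we may assume $Y\ge\log^2r$. Each $m\le Z$ is then coprime to $\gg Y/\log r$ odd primes $p\le Y$. Each integer up to $c_1r^2$ has $O(\log r)$ representations as $mp^2$ or $mp^4$. Summing Lemma \ref{spread} over $m$ and $p$, and applying (\ref{parseval}), gives (\ref{short}).

Now let $y\ge y_1$, where $y_1$ is a large constant, and put $R=r/(4\pi y)$. We split (\ref{expansion}) at $|\lambda|=2R$.

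{\bf The terms with $|\lambda|>2R$.} Evaluating the $\lambda$-th Fourier coefficient at height $r/(4\pi|\lambda|)$ gives $B(L',\lambda)\ll|\lambda|^{N/2}\|F\|_\infty$. By Lemma \ref{bessel}, these terms contribute $O(e^{-cr}\|F\|_\infty)$.

{\bf The terms with $|\lambda|\le2R$.} There are none unless $R\ge\frac12$. The lattice $L'$ has $O(m^{N/2-1})$ vectors with $|\lambda|^2=m$. Hence
$$\sum_{0<|\lambda|\le2R}k_r(4\pi|\lambda|y)^2\ll R^{N-2}\sum_{m\le4R^2}\min\Big(r^{1/3},\Big|1-\frac m{R^2}\Big|^{-1/2}\Big)\ll R^N+R^{N-2}r^{1/3}.$$
We apply the Cauchy--Schwarz inequality and (\ref{short}) with $Z=4R^2$. The square of the contribution of these terms is
\begin{equation}\label{final}
\ll r^N\big(1+r^{1/3}R^{-2}\big)\min\big(1,(R/r)^{1/2}\log^2r\big)\ll r^N\min\big(1,y^{-1/2}\log^2r\big)+r^{N-1/6}\log^2r .
\end{equation}

The right side of (\ref{final}) is $O(r^N)$. The complement of the regions $y>y_1$ is compact, and (\ref{convex}) applies there. Altogether
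$$\|F\|_\infty\ll r^{N/2}+e^{-cr}\|F\|_\infty .$$
Cusp forms are bounded, so $\|F\|_\infty\ll r^{N/2}$. This is the first assertion of Theorem \ref{real}. The second follows from the first when $y\le y_1$, and from (\ref{final}) and the estimate for $|\lambda|>2R$ when $y\ge y_1$.\qed

\end{document}
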